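\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{example}{Example}[section]

\def\Q{\mathbb{Q}}
\def\C{\mathbb{C}}
\def\P{\mathbb{P}}
\def\prim{\mathrm{prim}}
\def\res{\mathrm{res}}
\def\GL{\mathrm{GL}}
\DeclareMathOperator{\codim}{codim}

\begin{document}

\begin{center}
{\LARGE\bf Hodge loci of small codimension come from joins}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove a converse to the join construction for smooth degree $d$ hypersurfaces of $\P^{n+1}$, valid for all even $n\ge 2$ and $d\ge 2+\frac4n$. Up to twice the codimension of the locus of linear cycles, minus $\frac{n(n+2)}8$, every Hodge locus is obtained by deforming the join of a linear cycle with a Hodge cycle of smaller dimension. This threshold is optimal except for the quadratic term. For fixed $d$ and large $n$ we determine the range of codimensions occupied by the joins of cycles of each given dimension. The Hodge conjecture follows on an explicit range of Hodge loci, and for each further range it is equivalent to the Hodge conjecture for degree $d$ hypersurfaces of one fixed dimension. The proof applies the recently proved Eisenbud--Green--Harris conjecture to the obstructions of all orders, and allows the Hodge loci to be non-reduced.
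\end{abstract}

\section{Introduction}
\label{intro}

Fix an even integer $n\ge2$ and a degree $d\ge 2+\frac4n$, and put $m:=\frac n2+1$. Let $U$ be the space of degree $d$ forms $f$ defining a smooth hypersurface $X_f\subseteq\P^{n+1}$. The pairs $(f,\lambda)$ with $f\in U$ and $0\neq\lambda\in H^{\frac n2,\frac n2}(X_f,\Q)_\prim$ form an analytic space. Its germ at $(f,\lambda)$ is the locus $V_\lambda\subseteq(U,f)$ where the parallel transport of $\lambda$ stays a Hodge cycle. By a \textit{Hodge locus} we mean an irreducible component $V$ of this space, with its reduced structure, and we set $\codim V:=\dim U-\dim V$. Write
$$
\ell_r:=\binom{r+d-1}{d}-r^2\quad (r\ge1),\qquad \ell_r:=0\quad(r\le0).
$$
The hypersurfaces containing a linear cycle $\P^{\frac n2}$ give a Hodge locus of codimension $\ell_m$. The \textit{linear cycles conjecture} asserts that this is the smallest possible codimension, and that for $d\ge2+\frac6n$ only linear cycles attain it.

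For surfaces the conjecture is a theorem of Green \cite{green} and Voisin \cite{voisin88}, and Voisin \cite{voisin89} showed that conics give the next component. In higher dimension, Otwinowska \cite{otw02,otw03,otw04} proved the conjecture for $d\gg n$. She also showed, again for $d\gg n$, that the Hodge loci whose codimension is at most a fixed multiple of $\ell_m$ come from algebraic cycles of small degree. Movasati \cite{movasatiNL} and Villaflor \cite{villaflor} studied the components through the Fermat variety without assuming $d$ large. Duque Franco and Villaflor \cite{DV} then showed that Zariski tangent spaces alone cannot recognize linear cycles, by constructing \textit{fake linear cycles} in every degree. Their tool is the \textit{join}, which takes cycles $Z_1\subseteq\{g(y)=0\}$ and $Z_2\subseteq\{h(w)=0\}$ to the cycle $J(Z_1,Z_2)\subseteq\{g(y)+h(w)=0\}$ swept out by the lines meeting both.

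Our first result says that, well beyond the minimal codimension, joins account for all Hodge loci.

\begin{theorem}
\label{thmjoin}
Let $V$ be a Hodge locus with
$$
\codim V<2\ell_m-\binom m2 .
$$
Then either $V$ is the locus of a multiple of a linear cycle, or there is an integer $1\le c\le m-1$ such that $V$ contains a pair
\begin{equation}
\label{eqjoin}
f_0=g(y_1,\ldots,y_{2c})+\sum_{i=1}^{m-c}\left(x_iz_i^{d-1}+x_i^d\right),\qquad \lambda_0=J(\mu,M)_\prim .
\end{equation}
Here $\mu$ is a Hodge cycle on the smooth hypersurface $\{g=0\}$ of dimension $2c-2$, and $M=\{x=0\}$ is a linear cycle of the second summand.
\end{theorem}

We deduce this from a quantitative statement, in terms of the following invariant. Let $\eta$ be the hyperplane class.

\begin{definition}
A class $\lambda\in H^n(X,\Q)$ is \textit{supported on} a linear subspace $L\subseteq\P^{n+1}$ if, modulo $\Q\eta^{\frac n2}$, it lies in the image of $H_n(X\cap L,\Q)$. The \textit{excess} $c(V)\in\{0,\ldots,m\}$ of a Hodge locus $V$ is the least $c$ such that every $(f,\lambda)\in V$ is supported on some $\P^{\frac n2+c}$.
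\end{definition}

Thus excess $0$ means multiples of linear cycles, and excess at most $m$ is no condition. Define $\beta_0:=\ell_m$, and for $1\le c\le m$
$$
\beta_c:=\begin{cases}2\ell_m-\ell_{m-c}-\binom m2&\text{if }d\ge4,\\[1mm] \ell_m+\ell_{m-1}-\ell_{m-1-c}&\text{if }d=3.\end{cases}
$$
This sequence is non-decreasing, and $\beta_m\ge2\ell_m-\binom m2$.

\begin{theorem}
\label{thmbound}
Every Hodge locus $V$ of excess $c$ satisfies
$$
\beta_c\le\codim V\le\ell_{m+c}.
$$
If $1\le c\le m-1$, then $V$ contains a join \eqref{eqjoin} with this value of $c$.
\end{theorem}

Since $\beta_1>\beta_0$ for $d\ge2+\frac6n$, the first step of this theorem is the linear cycles conjecture. For $d\ge 4$, $\beta_1$ is the bound obtained at the Fermat point in \cite{villaflor}. Pairs of linear cycles come within $\binom m2$ of the lower bound (Example \ref{expairs}). When $d$ and $c$ are fixed and $m\to\infty$, both bounds are
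\begin{equation}
\label{eqasym}
\ell_m+c\,\frac{m^{d-1}}{(d-1)!}+O(m^{d-2}).
\end{equation}
In large dimension the smallest codimensions therefore lie in separated clusters, and the $c$-th cluster consists of deformations of joins with Hodge cycles of dimension $2c-2$. In contrast with the range $d\gg n$, arbitrary Hodge cycles of lower dimension appear arbitrarily close to the minimal codimension, in relative terms. This makes it possible to say exactly how hard the Hodge conjecture is on these loci.

\begin{theorem}
\label{thmHC}
Let $1\le c\le m-1$, and consider the following statements.
\begin{itemize}
\item[(i)] The Hodge conjecture holds for all smooth degree $d$ hypersurfaces of dimension $2c-2$.
\item[(ii)] In dimension $n$, every Hodge locus of codimension less than $\beta_{c+1}$ consists of algebraic classes.
\end{itemize}
Then (i) implies (ii). They are equivalent if $\ell_{m+c}<\beta_{c+1}$, which holds for all $n$ large with respect to $d$ and $c$.
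\end{theorem}

Statement (i) is known for surfaces, for fourfolds of degree at most five \cite{zucker,CM}, and for cubic eightfolds \cite{terasoma}. Every Hodge cycle at a very general point of a family stays a Hodge cycle along the family, so we get the following.

\begin{cor}
The Hodge conjecture holds for the very general member of any irreducible subvariety of $U$ whose codimension is less than
$$
\beta_3\ \ (n\ge4),\qquad\beta_4\ \ (d\le5,\ n\ge6),\qquad\beta_6\ \ (d=3,\ n\ge10).
$$
\end{cor}

Our framework comes from Otwinowska \cite{otw04}, who builds on Voisin \cite{voisin89}. She attaches to a Hodge cycle a sequence of ideals describing its Hodge locus to all orders, differentiates the relations they contain, and concludes by monodromy. Her asymptotic estimates for Hilbert functions are replaced here by the Eisenbud--Green--Harris conjecture \cite{EGH}, proved in the 2026 preprint \cite{openai}. This is the only unpublished result on which our proofs rely.

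Applied to the Artinian Gorenstein ideal of $\lambda$, it immediately gives $\codim V\ge\ell_m$, and it shows that the ideal contains many linear forms when $\codim V$ is small. The difficulty is that $\lambda$ need not be supported on their zero locus, as the fake linear cycles show. The new step is to view the first obstruction to this support, whatever its order, as a low degree subspace of the Jacobian ring. We then prove that each obstructed linear form adds at least as much to the codimension of $V$ as it removed from the bound for the tangent space.

Section \ref{sec2} collects the facts we use about periods and Hilbert functions. Section \ref{sec3} characterizes support on a linear subspace by the vanishing of periods. Section \ref{sec4} proves two estimates in the Jacobian ring, and Section \ref{sec5} deduces the inequalities of Theorem \ref{thmbound}. Section \ref{sec6} produces the joins and completes the proofs of the three theorems.

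\section{Preliminaries}
\label{sec2}

Let $S$ be the polynomial ring in $2m=n+2$ variables, and let $\sigma:=m(d-2)$. The hypothesis $d\ge2+\frac4n$ is equivalent to $\sigma\ge d$. For $f\in U$ we write $J^f$ for the Jacobian ideal and $R=S/J^f$ for the Jacobian ring, which is Artinian Gorenstein with socle in degree $2\sigma$.

\subsection{Period functionals associated to a Hodge cycle}

A polynomial $\phi$ acts on a linear functional $\Theta$ on $S_D$ by $(\phi\Theta)(\psi):=\Theta(\phi\psi)$. By duality in $R$, the functionals on $S_D$ killed by $J^f$ are identified with $R_{2\sigma-D}$, and this action becomes multiplication in $R$.

\begin{definition}
For $\lambda\in H^n(X_f,\Q)_\prim$ and $j\ge-1$, let $\Lambda_j$ be the functional on $S_{\sigma+jd}$ given by
$$
\Lambda_j(\phi):=(m+j-1)!\int_{X_f}\lambda\cup\res\left(\frac{\phi\,\Omega}{f^{m+j}}\right),
$$
where $\Omega$ is the standard generator of $H^0(\Omega^{n+1}_{\P^{n+1}}(n+2))$.
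\end{definition}

By Griffiths' theorem \cite[Chapter 6]{voisinbook}, these residues span $F^{m-1-j}H^n(X_f)_\prim$, and such a residue lies in $F^{m-j}$ exactly when $\phi\in J^f$. In particular, $\lambda$ is a Hodge cycle if and only if $\Lambda_{-1}=0$. Reduction of the pole order gives
\begin{equation}
\label{eqparts}
\Lambda_j(\phi\,\partial_if)=\Lambda_{j-1}(\partial_i\phi)\qquad(j\ge0).
\end{equation}
Under parallel transport of $\lambda$ each $\Lambda_j$ is holomorphic in $f$, and its derivative in the direction $h\in S_d$ is
\begin{equation}
\label{eqder}
\nabla_h\Lambda_j=-h\Lambda_{j+1}.
\end{equation}
If $\lambda$ is a non-zero Hodge cycle, then $\Lambda_0$ is non-zero and killed by $J^f$, so it is an element of $R_\sigma$. Its annihilator is the Artinian Gorenstein ideal $J^{f,\lambda}$ of \cite{DV}, and $J^{f,\lambda}_d$ is the Zariski tangent space of $V_\lambda$. The annihilators of the other $\Lambda_j$ are the ideals studied in \cite{otw04}.

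\subsection{Growth of ideals in the Jacobian ring}

Call a monomial \textit{admissible} if all its exponents are at most $d-2$. The \textit{lex segment} of size $r$ in degree $e$ consists of the $r$ lexicographically largest admissible monomials of degree $e$ in $2m$ variables.

\begin{theorem}[\cite{openai}, \cite{CL}]
\label{thmEGH}
Let $W\subseteq R_e$ be a subspace of dimension $r$, and let $j\ge0$. Then $\dim S_jW$ is at least the number of admissible monomials of degree $e+j$ divisible by a member of the lex segment of size $r$ in degree $e$.
\end{theorem}

Indeed, by the Artinian Eisenbud--Green--Harris theorem of \cite{openai}, a homogeneous ideal of $S$ containing a regular sequence of $2m$ forms of degree $d-1$ has the Hilbert function of a monomial ideal containing the $(d-1)$-th powers of the variables. Apply this to the ideal generated by $J^f$ and $W$. For monomial ideals the inequality is the Clements--Lindstr\"om theorem \cite{CL}.

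\subsection{Monodromy of hyperplane sections}

\begin{theorem}[Brylinski]
\label{thmRadon}
Let $P\subseteq\P^r$ be an irreducible projective variety of dimension $n+1$. The local system $IH^n(P\cap H,\C)$, defined for $H$ in a dense open set of hyperplanes, has at most one non-trivial irreducible constituent, counted with multiplicity.
\end{theorem}

This holds because the Radon transform is an equivalence between the categories of perverse sheaves on $\P^r$ and on its dual, modulo constant sheaves; see \cite{brylinski} or \cite[Chapter IV]{KW}. The intersection complex of $P$ is simple, and the above local system is the restriction of its transform to a dense open set.

\section{Hodge cycles supported on linear subspaces}
\label{sec3}

\begin{prop}
\label{propsupp}
Let $\lambda$ be a primitive Hodge cycle on $X_f$. Let $0\ne E\subseteq S_1$ be a subspace with zero locus $L$, and let $B:=(f+ES_{d-1})\cap U$. The following are equivalent.
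\begin{itemize}
\item[(a)] $\lambda$ is supported on $L$.
\item[(b)] $\lambda$ stays a Hodge cycle in a neighbourhood of $f$ in $B$.
\item[(c)] $E^{j+1}\Lambda_j=0$ for all $j\ge0$.
\end{itemize}
If they hold, then $\lambda$ extends to a flat section over $B$ which at every point is a Hodge cycle supported on $L$.
\end{prop}

\begin{proof}
All the hypersurfaces $X_b$, for $b\in B$, have the same section $Y:=X_b\cap L$. Hence the image of $H_n(Y,\Q)$ consists of monodromy invariant classes. By the theorem of the fixed part \cite{deligne}, the invariant classes form a constant Hodge structure. So (a) implies (b), as well as the last assertion.

By \eqref{eqder}, the Taylor coefficients of $\Lambda_{-1}$ along the line $f+th$ are non-zero multiples of the functionals $h^{j+1}\Lambda_j$ on $S_{\sigma-d}$. As $h$ runs over $ES_{d-1}$, the powers $h^{j+1}$ span $E^{j+1}S_{(j+1)(d-1)}$. Since $\sigma\ge d$, this shows that (b) is equivalent to (c).

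Assume (b). Decompose the variation of Hodge structure $H^n(X_b,\Q)$ over $B$ as $H^{\rm inv}\oplus H'$, where $H'$ is semisimple and has no invariants. We claim that $H'$ is zero or irreducible.

The linear system $\mathfrak d:=\C f+ES_{d-1}$ embeds $\P^{n+1}\setminus L$ as an open subset of a projective variety $P$. Indeed, for $0\neq l\in E$ the functions $l\phi/l^d$, with $\phi\in S_{d-1}$, generate the coordinate ring of $\{l\ne0\}$. For general $b$, the variety $X_b\setminus Y$ is open and dense both in $X_b$ and in the corresponding hyperplane section $P_b$ of $P$. By the decomposition theorem, $H^n(X_b)$ and $IH^n(P_b)$ have the same image in $H^n(X_b\setminus Y)$, namely its lowest weight part. The kernel of $H^n(X_b)\to H^n(X_b\setminus Y)$ is the image of $H_n(Y)$, which lies in $H^{\rm inv}$. Thus $H'$ is generically a subquotient of $IH^n(P_b)$, and the claim follows from Theorem \ref{thmRadon}.

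By (b) and analytic continuation, all the monodromy translates of $\lambda$ are Hodge cycles. Suppose that $\lambda$ has a non-zero component in $H'$. Its translates span $H'$, so $H'$ has type $(\frac n2,\frac n2)$. Then $F^mH^n$ lies in $H^{\rm inv}\otimes\C$ and is flat over $B$. Differentiating $\res(\phi\,\Omega/f^{m-1})$ in the direction $h$, we get $h\phi\in J^f$ for all $h\in ES_{d-1}$ and $\phi\in S_{\sigma-d}$. So $E\cdot R_{\sigma-1}=0$. This contradicts duality in $R$, because $0\ne E\subseteq S_1=R_1$. Therefore $\lambda$ is invariant.

By the global invariant cycle theorem \cite{deligne}, $\lambda$ is the restriction of a class on a smooth compactification of the smooth locus of the universal hypersurface over $\P(\mathfrak d)$. The part of that hypersurface lying over $\P^{n+1}\setminus L$ is a projective bundle, and $\P^{n+1}\setminus L$ is a vector bundle over a projective space. So the cohomology of this part is generated by $\eta$ and the hyperplane class of $\P(\mathfrak d)$. It follows that $\lambda$ restricts to a multiple of $\eta^{\frac n2}$ on $X_f\setminus Y$, which is (a).
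\end{proof}

\begin{cor}
\label{corclosed}
Let $V$ be a Hodge locus. If every pair in some non-empty open subset of $V$ is supported on a $\P^{\frac n2+c}$, then $c(V)\le c$.
\end{cor}

\begin{proof}
Condition (c) defines a closed analytic subset of $V\times\mathrm{Gr}(m-c,S_1)$. Its image in $V$ is analytic by properness. It contains an open set, so it is all of $V$.
\end{proof}

\section{Hilbert functions in the Jacobian ring}
\label{sec4}

The number $\ell_r$ counts the admissible monomials of degree $d$ in $r$ variables. For $r\ge1$, the difference $\Delta_r:=\ell_r-\ell_{r-1}$ counts those involving the last variable, and $\Delta_{r+1}-\Delta_r$ counts those in $r+1$ variables involving the last two. Hence
\begin{equation}
\label{eqDelta}
0=\Delta_1\le\Delta_2<\Delta_3<\cdots .
\end{equation}
From this and the definition of $\beta_c$ we obtain
\begin{equation}
\label{eqbeta}
\beta_{m-v}-\beta_{m-u}\le\ell_u-\ell_v\qquad(0\le v\le u\le m).
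\end{equation}

\begin{prop}
\label{propgrowth}
\
\begin{itemize}
\item[(i)] Let $0\ne Q\in R_\sigma$. Then $\dim S_1Q=m+c$ for some $0\le c\le m$, and $\dim S_dQ\ge\beta_c$.
\item[(ii)] Let $e\le\sigma-d+2$ and $1\le r\le u\le m$. If $W\subseteq R_e$ has dimension $r$, then
$$
\dim S_{d-1}W\ \ge\ m+\Delta_{m+1}+\ell_{m+1}-\ell_{m+2-r}\ \ge\ (2m-u)+\ell_u-\ell_{u-r}.
$$
\end{itemize}
\end{prop}

\begin{proof}
Put $a:=d-2$. In each case we count monomials and apply Theorem \ref{thmEGH}.

(i) Order the variables as $x_1>\cdots>x_m>y_1>\cdots>y_m$. The first admissible monomial of degree $\sigma$ is $A=(x_1\cdots x_m)^a$. Its admissible multiples of degree $\sigma+1$ are $Ay_1,\ldots,Ay_m$, so $c\ge0$. These are also the first $m$ admissible monomials of degree $\sigma+1$, and they have $\ell_m$ admissible multiples of degree $\sigma+d$. We now take $W=S_1Q$ and count the additional multiples when $c\ge1$.

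If $d\ge4$, the next $c$ monomials are $(A/x_m)y_1y_i$ with $1\le i\le c$. They contribute the monomials $(A/x_m)y_1\nu$, where $\nu$ is admissible of degree $d$ in the $y_i$, involves one of $y_1,\ldots,y_c$, and is not divisible by $y_1^a$. There are $\ell_m-\ell_{m-c}-\binom m2$ of these.

If $d=3$ and $c\le m-1$, the next $c$ monomials are $(A/x_m)y_1y_i$ with $2\le i\le c+1$. They contribute the monomials $(A/x_m)y_1\nu$, where $\nu$ is a squarefree cubic monomial in $y_2,\ldots,y_m$ involving one of $y_2,\ldots,y_{c+1}$. There are $\ell_{m-1}-\ell_{m-1-c}$ of these. The case $c=m$ follows because $\beta_m=\beta_{m-1}$ for cubics.

(ii) The number of admissible monomials of degree $d-1$ in $m+1$ variables is $m+\Delta_{m+1}$. Indeed, $m$ of them have last exponent $a$, and multiplication by the last variable matches the others with the monomials counted by $\Delta_{m+1}$. This gives the first inequality when $e=0$, since then $r=1$.

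If $e\ge1$, order the variables as $x_1>\cdots>x_{2m}$. As $e\le(m-1)a$, the first admissible monomial of degree $e$ is $A=x_1^a\cdots x_{p-1}^ax_p^b$, with $1\le b\le a$ and $p\le m-1$. Put $y_i:=x_{p+i}$ for $1\le i\le m+1$. The lex segment of size $r$ is
$$
A,\ (A/x_p)y_1,\ \ldots,\ (A/x_p)y_{r-1}.
$$
Its admissible multiples of degree $e+d-1$ include the $m+\Delta_{m+1}$ products of $A$ with an admissible monomial of degree $d-1$ in the $y_i$. They also include the $\ell_{m+1}-\ell_{m+2-r}$ products of $A/x_p$ with an admissible monomial of degree $d$ in the $y_i$ involving one of $y_1,\ldots,y_{r-1}$. This proves the first inequality.

For the second, \eqref{eqDelta} gives $\Delta_{m+1}\ge\Delta_u+m-u$. Comparing two sums of $r-1$ consecutive terms of \eqref{eqDelta} gives $\ell_{m+1}-\ell_{m+2-r}\ge\ell_{u-1}-\ell_{u-r}$. It remains to add these two inequalities.
\end{proof}

\begin{remark}
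The count in (i) shows that $\beta_c$ is non-decreasing in $c$. It also shows that $\beta_1>\beta_0$ as soon as there is an admissible monomial of degree $d+1$ in $m$ variables. This happens when $\sigma\ge d+1$, that is, when $d\ge2+\frac6n$.
\end{remark}

\section{Codimension of Hodge loci}
\label{sec5}

\begin{prop}
\label{proplower}
Every Hodge locus satisfies $\codim V\ge\beta_{c(V)}$.
\end{prop}

\begin{proof}
Let $V^\circ$ be a small connected open subset of the smooth locus of $V$, viewed as a submanifold of $U$. We will shrink it finitely many times. Let $T\subseteq S_d$ be its tangent bundle, whose fibres may be smaller than the Zariski tangent spaces $J^{f,\lambda}_d$.

We construct holomorphic subbundles $E_0\supseteq\cdots\supseteq E_s$ of the trivial bundle $S_1$ over $V^\circ$, of ranks $m\ge u_0>\cdots>u_s\ge0$. They will satisfy $E_s^{j+1}\Lambda_j=0$ on $V^\circ$ for all $j\ge0$, and at every point
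\begin{align}
\label{eqstep0}
\dim\frac{S_d}{T+E_0S_{d-1}}&\ge\beta_{m-u_0},\\
\label{eqstepi}
\dim\frac{T+E_iS_{d-1}}{T+E_{i+1}S_{d-1}}&\ge\ell_{u_i}-\ell_{u_{i+1}}\qquad(0\le i<s).
\end{align}

Let $E_0:=\{l\in S_1:l\Lambda_0=0\}$, which has constant rank $u_0$ after shrinking. Then $\dim S_1\Lambda_0=2m-u_0$. Differentiating $\Lambda_{-1}=0$ gives $T\Lambda_0=0$, so the quotient in \eqref{eqstep0} maps onto $S_d\Lambda_0$. Proposition \ref{propgrowth}(i) now gives $u_0\le m$ and \eqref{eqstep0}.

Suppose that $E=E_i$ has been constructed, with rank $u=u_i$. If all the $E^{j+1}\Lambda_j$ vanish identically, we stop. Otherwise let $j\ge1$ be the first index for which this fails, so that
\begin{equation}
\label{eqprev}
E^j\Lambda_{j-1}=0\quad\text{on }V^\circ.
\end{equation}
Powers of linear forms span $E^{j+1}$. After shrinking, we may therefore choose a holomorphic section $l$ of $E$ with $l^{j+1}\Lambda_j\ne0$, and assume that
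$$
\tau:E\longrightarrow\left(S_{\sigma+j(d-1)-1}\right)^\vee,\qquad\tau(l'):=l'\,l^j\Lambda_j,
$$
has constant rank $r\ge1$. Put $E_{i+1}:=\ker\tau$ and $W:=\tau(E)$.

The space $W$ is killed by $J^f$. Indeed, for $l'\in E$ and any partial derivative $\partial$, \eqref{eqparts} gives
$$
\Lambda_j(l'l^j\phi\,\partial f)=\Lambda_{j-1}\big(\partial(l'l^j\phi)\big),
$$
and this vanishes by \eqref{eqprev}, since $\partial(l'l^j\phi)\in E^jS$. So $W$ is an $r$-dimensional subspace of $R_e$, where
$$
e=\sigma+1-j(d-1)\le\sigma-d+2.
$$

Consider the surjection
$$
\rho:ES_{d-1}\longrightarrow S_{d-1}W,\qquad \rho(h):=h\,l^j\Lambda_j .
$$
It vanishes on $E_{i+1}S_{d-1}$. For $h\in T$, differentiating the identity $l^j\Lambda_{j-1}=0$ with \eqref{eqder} gives
\begin{equation}
\label{eqkey}
h\,l^j\Lambda_j=j\,(\nabla_hl)\,l^{j-1}\Lambda_{j-1}\ \in\ S_1\cdot l^{j-1}\Lambda_{j-1}.
\end{equation}
By \eqref{eqprev}, the last space is a quotient of $S_1/E$. Hence $\dim\rho(T\cap ES_{d-1})\le2m-u$. The quotient in \eqref{eqstepi} is isomorphic to
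$$
ES_{d-1}\big/\big((T\cap ES_{d-1})+E_{i+1}S_{d-1}\big),
$$
so its dimension is at least $\dim S_{d-1}W-(2m-u)$. By Proposition \ref{propgrowth}(ii) this is at least $\ell_u-\ell_{u-r}$, which proves \eqref{eqstepi}.

The ranks decrease strictly, so the construction stops. Adding \eqref{eqstep0} and all the inequalities \eqref{eqstepi}, and using \eqref{eqbeta}, we find
$$
\codim V\ \ge\ \beta_{m-u_0}+\ell_{u_0}-\ell_{u_s}\ \ge\ \beta_{m-u_s}.
$$
By Proposition \ref{propsupp}, every pair in $V^\circ$ is supported on the zero locus of $E_s$. Corollary \ref{corclosed} gives $c(V)\le m-u_s$, and the result follows because $\beta_c$ is non-decreasing.
\end{proof}

\begin{remark}
Movasati \cite[Conjecture 11]{movasatiHL} conjectured that if $V_\lambda$ is smooth, then $\lambda$ is supported on the zero locus of each linear form in $J^{f,\lambda}$. The proof gives this at the points of $V^\circ$ when the analytic scheme $V_\lambda$ is smooth there. In that case $E_0S_{d-1}\subseteq T$. If the construction did not stop at $E_0$, then \eqref{eqkey} would give $\dim S_{d-1}W<2m$. This contradicts Proposition \ref{propgrowth}(ii), since $\Delta_{m+1}\ge m$.
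\end{remark}

\begin{prop}
\label{propupper}
Let $V$ have excess $c$, and let $(f,\lambda)\in V$ lie on no other Hodge locus. Let $L=\P^{\frac n2+c}$ support $\lambda$, and let $E\subseteq S_1$ be its space of equations. Then $V$ contains the transport of $\lambda$ to every point of $B=(f+ES_{d-1})\cap U$, together with the $\GL_{2m}$-translates of these pairs. Moreover $\codim V\le\ell_{m+c}$.
\end{prop}

\begin{proof}
By Proposition \ref{propsupp} (or trivially if $E=0$), these pairs form a family of Hodge cycles parametrized by the connected manifold $\GL_{2m}\times B$. The family lies in a single irreducible component, which must be $V$. At $(1,f)$ the differential of $\GL_{2m}\times B\to U$ has image $J^f_d+ES_{d-1}$, so
$$
\codim V\le\dim(R/ER)_d.
$$
The ring $R/ER$ is an Artinian quotient of a polynomial ring in $m+c$ variables by forms of degree $d-1$. It is therefore a quotient of a complete intersection of $m+c$ such forms, whose degree $d$ part has dimension $\ell_{m+c}$.
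\end{proof}

\begin{example}
\label{expairs}
Let $1\le c\le m$ with $c(d-2)\ge2$. Let $X$ contain two linear cycles $L_1,L_2$ meeting in a $\P^{\frac n2-c}$, as the Fermat variety does, and let $\lambda=[L_1+L_2]_\prim$. Such pairs of linear spaces depend on $m^2+c(2m-c)$ parameters, and each pair imposes $2\binom{m+d-1}d-\binom{m-c+d-1}d$ conditions. A smooth hypersurface of degree at least three contains finitely many linear cycles. So $\lambda$ lies on a Hodge locus $V$ with
$$
\codim V\le2\ell_m-\ell_{m-c}\le\beta_c+\binom m2 .
$$

We check that $c(V)\ge c$. Let $Q_i\in R_\sigma$ be the functional $\Lambda_0$ of $[L_i]_\prim$. By Propositions \ref{propsupp} and \ref{propgrowth}(i), its annihilator in $S_1$ is the space $E_i$ of equations of $L_i$. If $l(Q_1+Q_2)=0$, then $lQ_1$ is killed by $E_1+E_2$. It is thus a functional on the degree $\sigma-1$ part of $R/(E_1+E_2)R$. This ring vanishes in degrees above $(m-c)(d-2)$, so $lQ_1=lQ_2=0$. Hence $l$ lies in $E_1\cap E_2$, which has dimension $m-c$, and Proposition \ref{propsupp} gives $c(V)\ge c$.

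In particular, two disjoint linear cycles give a Hodge locus of codimension at most $2\ell_m$ whose general member is supported on no hyperplane. In this sense the threshold of Theorem \ref{thmjoin} is optimal up to the term $\binom m2$.
\end{example}

\section{Joins and algebraic cycles}
\label{sec6}

Let $1\le c\le m-1$ and $u:=m-c$. Let $f_0$ be as in \eqref{eqjoin}, and put
$$
X:=X_{f_0},\qquad X_0:=\{g=0\}\subseteq\P^{2c-1}.
$$
The section $X\cap\{x=0\}$ is the cone over $X_0$ with vertex $M=\{x=y=0\}\simeq\P^{u-1}$. Blowing up the vertex gives a $\P^u$-bundle $p:C\to X_0$ with a morphism $q:C\to X$. In cohomology, the join with $M$ is the algebraic correspondence
$$
J(\,\cdot\,,M):=q_*p^*:H^{2c-2}(X_0,\Q)\longrightarrow H^n(X,\Q).
$$

\begin{prop}
\label{propcone}
The map $J(\,\cdot\,,M)$ has the same image as $H_n(X\cap\{x=0\},\Q)$, and it has a left inverse given by an algebraic correspondence. In particular, $\mu$ is a Hodge cycle, or is algebraic, if and only if the same holds for $J(\mu,M)_\prim$.
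\end{prop}

\begin{proof}
The cone minus $M$ is a vector bundle of rank $u$ over $X_0$, and $\dim M<\frac n2$. So the $n$-th homology of the cone is $H_{n-2u}(X_0)=H^{2c-2}(X_0)$. This gives the first assertion.

Choose $\omega$ with $\omega^{d-1}=-1$. Then $X\cap\{x=\omega z\}$ is a second cone over $X_0$, with corresponding maps $p'$ and $q'$. The two cones meet exactly along $X_0=X\cap\{x=z=0\}$. There the tangent space of $X$ is $TX_0\oplus\C^{2u}$, and the cones contribute the complementary subspaces $\{x=0\}$ and $\{x=\omega z\}$ of $\C^{2u}$. So $q$ and $q'$ are transverse, with fibre product $X_0$. Therefore $p'_*q'^*q_*p^*$ is the identity.
\end{proof}

The next two proofs use the following observation. If $X_f$ is smooth and $L=\{x_1=\cdots=x_u=0\}$, then the $u$ derivatives $\partial f/\partial x_i$ have no common zero on the singular locus of $f|_L$. Hence
\begin{equation}
\label{eqsing}
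\dim\mathrm{Sing}(f|_L)\le u-1.
\end{equation}
Since $\dim L=2c-1+u$, the form $f|_L$ is non-zero, and a general $\P^{2c-1}\subseteq L$ cuts $X_f$ in a smooth hypersurface.

\begin{proof}[Proof of Theorems \ref{thmjoin} and \ref{thmbound}]
The inequalities of Theorem \ref{thmbound} are Propositions \ref{proplower} and \ref{propupper}. Suppose that $1\le c=c(V)\le m-1$, and take $(f,\lambda)$, $L$ and $B$ as in Proposition \ref{propupper}. By \eqref{eqsing} we can choose coordinates $(x,y,z)$ such that $L=\{x=0\}$ and $g(y):=f(0,y,0)$ defines a smooth hypersurface of $\P^{2c-1}$. Consider
$$
f_t:=f(0,y,tz)+\sum_{i=1}^{u}\left(x_iz_i^{d-1}+x_i^d\right).
$$
The form $f_0$ is smooth, and hence so is $f_t$ for small $t$. For small $t>0$, the substitution $z\mapsto z/t$ takes $f_t$ into $B$. Proposition \ref{propupper} thus gives a continuous path $(f_t,\lambda_t)$ in $V$, with every $\lambda_t$ supported on $L$.

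Parallel transport to $t=0$ gives a pair $(f_0,\lambda_0)$, which lies in $V$ because $V$ is closed. Condition (c) of Proposition \ref{propsupp} is closed too, so $\lambda_0$ is supported on $L$. By Proposition \ref{propcone}, $\lambda_0=J(\mu,M)_\prim$ for a Hodge cycle $\mu$. This proves Theorem \ref{thmbound}.

Under the hypothesis of Theorem \ref{thmjoin} we have $\codim V<\beta_m$, so $c(V)\le m-1$. If $c(V)\ge1$, we have just found a join in $V$. If $c(V)=0$, the supporting $\P^{\frac n2}$ must lie in $X_f$, and $\lambda$ is a multiple of its primitive class. By Proposition \ref{propupper}, $V$ is then the locus of this multiple of a linear cycle.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmHC}]
Assume (i), and let $(f,\lambda)$ lie on a Hodge locus of codimension less than $\beta_{c+1}$. By Theorem \ref{thmbound}, $\lambda$ is supported on some $L=\P^{\frac n2+c}$. Put $Y:=X_f\cap L$. If $c=1$, then $H_n(Y,\Q)$ is spanned by the components of $Y$, and $\lambda$ is algebraic.

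Let $c\ge2$, and let $Y^\circ$ be the smooth locus of $Y$. By \eqref{eqsing}, its complement has dimension less than $\frac n2$. So, up to a Tate twist,
$$
H_n(Y,\Q)\simeq H^{2c-2}(Y^\circ,\Q).
$$
Fix a general $\Pi=\P^{2c-2}\subseteq L$. The subspaces $\P^{2c-1}\subseteq L$ containing $\Pi$ cut out sections $Y_b$, for $b\in\P^u$. A general $Y_b$ is a smooth degree $d$ hypersurface of dimension $2c-2$ contained in $Y^\circ$. By the Lefschetz theorem for general linear sections of smooth quasi-projective varieties \cite[Part II, \S1.2]{GM}, the restriction
\begin{equation}
\label{eqinj}
H^{2c-2}(Y^\circ,\Q)\longrightarrow H^{2c-2}(Y_b,\Q)
\end{equation}
is injective. In particular, $H_n(Y,\Q)$ is a pure polarizable Hodge structure. By semisimplicity, $\lambda$ is the image of a Hodge class $\alpha\in H^{2c-2}(Y^\circ,\Q)$, modulo $\eta^{\frac n2}$.

The $Y_b$ are the fibres of the blow-up $Y'$ of $Y^\circ$ along the smooth hypersurface $D:=Y\cap\Pi$ of $\Pi$. By (i), $\alpha|_{Y_b}$ is algebraic for general $b$. The relative Hilbert scheme has countably many components, so the representing cycles can be chosen in a family over a generically finite cover of $\P^u$. Pushing this family forward and dividing by the degree of the cover, we get a rational cycle $Z'$ on $Y'$ with $[Z']|_{Y_b}=\alpha|_{Y_b}$.

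Let $Z$ be the image of $Z'$ in $Y^\circ$. The pull-back of $[Z]$ differs from $[Z']$ by a class supported on the exceptional divisor. Hence $(\alpha-[Z])|_{Y_b}$ lies in the Gysin image of $H^{2c-4}(D,\Q)$. As $\dim D=2c-3$, this group is $\Q\eta^{c-2}$. The injectivity of \eqref{eqinj} gives $\alpha-[Z]\in\Q\eta^{c-1}$. Taking the closure of $Z$ in $Y$, we conclude that $\lambda$ is algebraic. This proves (ii).

Conversely, assume (ii) and $\ell_{m+c}<\beta_{c+1}$. Let $\mu$ be a middle degree Hodge cycle on a smooth degree $d$ hypersurface $\{g=0\}\subseteq\P^{2c-1}$, and form $(f_0,\lambda_0)$ as in \eqref{eqjoin}. By Proposition \ref{propcone} it is enough to show that $\lambda_0$ is algebraic, and we may assume $\lambda_0\ne0$. This class is supported on $\{x=0\}$. The family $\GL_{2m}\times B$ in the proof of Proposition \ref{propupper} then places $(f_0,\lambda_0)$ on a Hodge locus of codimension at most $\ell_{m+c}$. So $\lambda_0$ is algebraic by (ii).

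Finally, \eqref{eqasym} shows that $\ell_{m+c}<\beta_{c+1}$ for all large $m$.
\end{proof}

\end{document}
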